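\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\dof}{\bf\boldmath}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Open Question}

\begin{document}
\title{Porous Sets, Quasispheres, and Fractal Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every porous subset of $\R^d$ can be moved into high-density fractal
percolation by a quasiconformal map with dilatation close to $1$. In
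particular, the sheets of fractal percolation may be taken to be
genuine surfaces, in every dimension. The proof is a multiscale
construction in which the distortion created at one scale is removed
at the next. The method also yields spheres that avoid a low-intensity
Brownian loop soup in $\R^3$, and nearly isometric copies of a
hyperplane that avoid low-intensity Poisson obstacles in hyperbolic
space, where totally geodesic planes are known not to do so.
\end{abstract}

\maketitle

\section{Introduction and results}\label{sec:intro}

Mandelbrot's {\dof fractal percolation} is a random compact set, made
by punching holes of every size in a cube. Fix integers $d,N\ge2$ and
let $p\in[0,1]$. For each $j\ge1$, divide $[0,1]^d$ into closed cubes
of side $N^{-j}$. Each of these {\dof $N$-adic cubes} is {\dof deleted}
with probability $1-p$, independently of the others. Let $F_j$ be the
union of the cubes of side $N^{-j}$ that are contained in no deleted
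cube, and let $F:=\bigcap_jF_j$. We write $F^\infty$ for the union of
independent copies of $F$, one in each cube $z+[0,1]^d$ with
$z\in\Z^d$.

For $p$ near $1$, the set $F$ separates two opposite faces of the cube
with positive probability. This is called {\dof sheet percolation}.
The definition says nothing about the shape of a sheet, and our aim is
to find out which shapes $F$ contains.

A closed set $X\subset\R^d$ is {\dof $\kappa$-porous} if, for all
$x\in\R^d$ and $0<r\le1$, there is a point $y$ with $|y-x|\le r$ and
$\dist(y,X)\ge\kappa r$. It is {\dof porous} if this holds for some
$\kappa>0$. Hyperplanes, round spheres and the standard carpets and
sponges are porous. A compact set is porous if and only if its Assouad
dimension is less than $d$ (see \cite{luu}), so this property is
preserved by similarities.

An {\dof $\eta$-perturbation} is a $(1+\eta)$-quasiconformal
homeomorphism $f$ of $\R^d$ such that $|f(x)-x|\le\eta$ for all $x$. A
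{\dof $K$-quasisphere} is the image of a round $(d-1)$-sphere under a
$K$-quasiconformal homeomorphism of $\R^d$.

\begin{thm}\label{main}
Let $d,N\ge2$ and $\kappa,\eta\in(0,1)$. There exists
$C=C(d,N,\kappa,\eta)$ such that the following holds on an event of
probability at least $1-C(1-p)$. For every $\kappa$-porous set
$X\subset\R^d$ there is an $\eta$-perturbation $f$ with
$$
f(X)\cap[0,1]^d\subseteq F.
$$
\end{thm}

When $X$ is a hyperplane, we obtain a sheet that is cut from a
quasiconformal image of $\R^{d-1}$. For $p<1$ one cannot replace
`quasiconformal' by `bi-Lipschitz', since $F$ contains no rectifiable
arc \cite{bjjkp}. Nor can the dependence on $\kappa$ be removed; see
Section~\ref{sec:crit}.

\begin{cor}\label{spheres}
Let $d,N\ge2$.
\begin{enumerate}
\item[(a)] Let $X\subset\R^d$ be compact and porous, and let $K>1$. If
$p$ is sufficiently close to $1$ then, almost surely on
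$\{F\ne\varnothing\}$, the set $F$ contains the image of $X$ under a
$K$-quasiconformal homeomorphism of $\R^d$. In particular, this applies
to $K$-quasispheres.
\item[(b)] If $p$ is sufficiently close to $1$, there exist $c,C>0$
such that, for all $r>0$, with probability at least $1-Ce^{-cr}$ the
set $F^\infty\cap B(0,r)$ contains a topological $(d-1)$-sphere that
encloses the origin.
\end{enumerate}
\end{cor}

The method applies also to continuum models. Let $\mu$ be a measure on
the compact subsets of $\R^d$ of positive diameter. Suppose that $\mu$
is invariant under translations and dilations, and that
\begin{equation}\label{thin}
\mu\{A:\diam A\ge1,\ A\cap B(0,1)\ne\varnothing\}<\infty.
\end{equation}
A {\dof soup} of intensity $\alpha$ is a Poisson process with intensity
measure $\alpha\mu$. The Brownian loop soup in $\R^3$ is an example,
since the loops crossing a given annulus have finite measure
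\cite{jl}.

\begin{thm}\label{soup}
Let $d\ge2$ and $K>1$. If $\alpha>0$ is sufficiently small then,
almost surely, every bounded set is enclosed by a $K$-quasisphere that
meets no member of the soup.
\end{thm}

Thus, at low intensity, no unbounded family of Brownian loops is held
together even by linking.

Our last result concerns hyperbolic space
$\HH^{d+1}=\R^d\times(0,\infty)$. For compact $X\subset\R^d$, let
$\hull X$ be the intersection of all closed hyperbolic half-spaces
whose ideal boundaries contain $X$. If $X$ is a round sphere then
$\hull X$ is a totally geodesic hyperplane.

\begin{thm}\label{hyp}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] Let $X\subset\R^d$ be compact and porous, and let $L>1$ and
$D>0$. Let $\Pi$ be a Poisson process in $\HH^{d+1}$ of sufficiently
small constant intensity. Almost surely, some $L$-bi-Lipschitz
diffeomorphism of $\HH^{d+1}$ maps $\hull X$ into
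$\{z:\dist(z,\Pi)>D\}$.
\item[(b)] Let $\Gamma$ be a connected graph of bounded degree that is
quasi-isometric to $\HH^{d+1}$. For site percolation on $\Gamma$ with
density sufficiently close to $1$, almost surely $\HH^d$ embeds
quasi-isometrically in an open cluster, equipped with its own graph
metric.
\end{enumerate}
\end{thm}

Section~\ref{sec:rem} describes earlier work and the idea of the proof.
The results above are proved in Section~\ref{sec:pfs}, each by
exhibiting a measurable event on which the stated property holds.
Section~\ref{sec:crit} contains a lower bound for the associated
critical probabilities, and two questions.

\section{Remarks}\label{sec:rem}

\subsection{Paths and sheets}
The model was introduced in \cite{man}, and a recent survey is
\cite{kt}. Chayes, Chayes and Durrett \cite{ccd} proved that, when
$d=2$ and $p$ is large, $F$ has connected crossings with positive
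probability. These may be taken to be arcs \cite{meester}, and indeed
H\"older curves \cite{bcjm}. Sheet percolation was established for
$d=3$ by Chayes, Chayes, Grannan and Swindle \cite{ccgs}, and was
studied for general $d$ in \cite{orz}. Connectivity in soups is treated
in \cite{bc}. Jego and Lupu \cite{jl} use \cite{ccgs} to show that the
three-dimensional Brownian loop soup has a phase with bounded clusters.

A sheet is defined through the paths that it blocks. A blocking set
may have handles at every scale, and need not be a manifold at any
point. We know of no earlier proof that $F$ contains a topological
$2$-disc when $d\ge3$. Theorem~\ref{main} provides discs and spheres of
the largest possible dimension. Their parametrizations are bi-H\"older
with exponent arbitrarily close to $1$, since this is true locally of
quasiconformal maps with dilatation near $1$.

\subsection{Obstacles in hyperbolic space}
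Benjamini, Jonasson, Schramm and Tykesson \cite{bjst} showed that the
vacant set of a low-intensity Boolean model in $\HH^2$ contains
complete geodesics. Turning to higher dimensions, they showed
\cite[Sect.~5]{bjst} that the vacant set contains no totally geodesic
$2$-plane, at any positive intensity. Theorem~\ref{hyp}(a) therefore
fails for $L=1$, while for every $L>1$ it holds even for hyperplanes.

The closest deterministic results known to us concern quasi-arcs. Bonk
and Kleiner \cite{bk} used these to embed $\HH^2$ in hyperbolic groups,
and Mackay and Sisto \cite{ms} constructed quasi-arcs that avoid
separated families of obstacles. Those constructions are
one-dimensional.

\subsection{Removing distortion}
It is easy to push a porous set away from sparse holes of one size. The
difficulty is that some points are pushed at every scale, and the
resulting distortion is unbounded. We therefore precede each push by a
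map that strictly reduces the distortion at every point near the set
where it is close to the permitted maximum.

This map has two ingredients. When the gradient of our distortion
functional is an invertible matrix, excess distortion can be moved into
the pores of the set, which are never touched again. When the gradient
is singular, a plane wave reduces the distortion to second order. The
second mechanism is Iwaniec's discovery \cite{iw} that the linear
dilatation is not rank-one convex for $d\ge3$; see also \cite{hm}.
Lemma~\ref{concave} is a version of this fact for a smooth functional.
The scheme of successive oscillations at separated scales is that of
Nash \cite{nash} and Kuiper \cite{kuiper}. David and Toro \cite{dt}
used repeated corrugation to build snowflaked hyperplanes in $\R^d$.

\section{Proofs}\label{sec:pfs}

We write $B(x,r)$ for an open ball, $U(X,r)$ for the open
$r$-neighbourhood of $X$, and $|A|$ for the operator norm of a matrix.
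For a smooth map $u$, let $\|u\|$ be the largest of $\sup|u|$,
$\sup|Du|$ and the Lipschitz constant of $Du$. A set is
{\dof $r$-separated} if its distinct points are at distance at least
$r$ from each other.

All our results rest on the following deterministic statement.

\begin{prop}\label{avoid}
Let $d\ge2$ and $\kappa,\eta\in(0,1)$. There exist $\rho>0$ and $M_0$
with the following property. Let $M\ge M_0$ and $r_k:=M^{-k}$. Let
$X\subset\R^d$ be $\kappa$-porous and, for each $k\ge0$, let
$Z_k\subset\R^d$ be $r_k$-separated. Then there is an
$\eta$-perturbation $f$ such that
$$
\dist(f(X),Z_k)\ge\rho r_k,\qquad k\ge0.
$$
\end{prop}

It is important that $\rho$ does not depend on $M$. We use the
following standard facts about quasiconformal homeomorphisms of $\R^d$;
see \cite{vais} and \cite[Chap.~11]{hei}.
\begin{enumerate}
\item[(Q1)] A diffeomorphism is $H^{d-1}$-quasiconformal if, at every
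point, the ratio of the extreme singular values of its derivative is at
most $H$.
\item[(Q2)] A non-constant locally uniform limit of $K$-quasiconformal
homeomorphisms is a $K$-quasiconformal homeomorphism. Those fixing two
given points form a compact family. The $1$-quasiconformal ones are the
similarities.
\item[(Q3)] There is a finite function $\omega=\omega_d$ such that every
$2$-quasiconformal $f$ satisfies
$|f(a)-f(x)|\le\omega(t)|f(z)-f(x)|$ whenever $|a-x|\le t|z-x|$.
\end{enumerate}

\subsection{Two properties of porous sets}
The first lemma is due to V\"ais\"al\"a \cite{vpor}. We prove the form
that we need.

\begin{lemma}\label{inv}
For $\kappa\in(0,1)$ there exists $\kappa'=\kappa'(d,\kappa)\in(0,1)$
such that $f(X)$ is $\kappa'$-porous whenever $X$ is $\kappa$-porous
and $f$ is a $1$-perturbation.
\end{lemma}

\begin{proof}
Let $y=f(x)$ and $0<r\le1$. Let $x_1$ be a point of
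$f^{-1}(\partial B(y,r))$ closest to $x$, and let $s:=|x_1-x|\le3$.
Choose $x'$ with $|x'-x|\le s/3$ and $\dist(x',X)\ge\kappa s/3$. Then
$|f(x')-y|\le r$. One of the points $a\in\{x,x_1\}$ satisfies
$|f(a)-f(x')|\ge r/2$, and $|a-x'|\le(4/\kappa)|z-x'|$ for all
$z\in X$. By (Q3), $\dist(f(x'),f(X))\ge r/(2\omega(4/\kappa))$.
\end{proof}

\begin{lemma}\label{sink}
If $X$ is $\kappa$-porous, where $\kappa\in(0,1)$, there is a smooth
vector field $w$ on $\R^d$ with $\|w\|\le C(d,\kappa)$ and $\dv w=-1$
on $U(X,\kappa/2)$.
\end{lemma}

\begin{proof}
Let $(\psi_j)$ be a smooth partition of unity, formed by the lattice
translates of one function, with $\psi_j$ supported in
$B(y_j,\kappa/2)$. Choose $v_j$ with $|v_j|\le1$ and
$\dist(y_j+v_j,X)\ge\kappa$, and set
$$
w(y):=-\sum_jv_j\int_0^1\psi_j(y-sv_j)\,ds.
$$
Boundedly many terms contribute near any point, which gives the bound
on $\|w\|$. Also
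$$
\dv w(y)=-\sum_j\bigl[\psi_j(y)-\psi_j(y-v_j)\bigr],
$$
and $\psi_j(y-v_j)=0$ when $y\in U(X,\kappa/2)$.
\end{proof}

\subsection{The distortion functional}
For a positive-definite symmetric matrix $G$ and an invertible matrix
$A$, let $A\star G:=|\det A|^{-2/d}AGA^T$. The {\dof strain} of a
diffeomorphism $f$ of $\R^d$ is the matrix field
$G_f(y):=Df(f^{-1}(y))\star I$. It has determinant $1$, and
\begin{equation}\label{chain}
G_{g\circ f}(g(y))=Dg(y)\star G_f(y).
\end{equation}
For an integer $m\ge2$, define
$$
\Phi(G):=\frac1m\log\tr G^m+\frac1m\log\tr G^{-m},\qquad
T(G):=\frac{G^m}{\tr G^m}-\frac{G^{-m}}{\tr G^{-m}}.
$$
Both are unchanged when $G$ is multiplied by a positive scalar. The
ratio of the extreme eigenvalues of $G$ is at most $e^{\Phi(G)}$. By
(Q1), therefore,
\begin{equation}\label{qc}
f\text{ is $e^{(d-1)\ell}$-quasiconformal if }
\Phi(G_f)\le2\ell\text{ everywhere}.
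\end{equation}
Taylor's theorem gives, locally uniformly in $G$,
\begin{equation}\label{taylor}
\Phi((I+E)\star G)=\Phi(G)+2\tr(T(G)E)+S_G(E,E)+O(|E|^3),
\end{equation}
where $S_G$ is a symmetric bilinear form that depends continuously on
$G$.

\begin{lemma}\label{concave}
Let $\ell>0$. For all sufficiently large $m$ we have $\Phi(I)\le\ell$,
and the following holds. If $\Phi(G)=\ell$ and $T=T(G)$ is singular,
there exist $b,n\in\R^d$ with
\begin{equation}\label{three}
Tn\ne0,\qquad b\cdot Tn=0,\qquad S_G(bn^T,bn^T)<0.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Phi(I)=(2/m)\log d$. For the second claim, work in an
orthonormal eigenbasis $(e_i)$ of $G$, with eigenvalues $\lambda_i$.
Let
$$
P_i:=\lambda_i^m/\tr G^m,\qquad P_i':=\lambda_i^{-m}/\tr G^{-m},
$$
so that $T$ is diagonal with entries $P_i-P_i'$. Give the label $0$ to
an index at which this entry vanishes, and the labels $+$ and $-$ to
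indices of a largest and a smallest eigenvalue. After multiplying $G$
by a scalar, we may assume that $\lambda_0=1$. Then
$\tr G^m=\tr G^{-m}=e^{m\ell/2}$.

Write $a_+:=\lambda_+$ and $a_-:=1/\lambda_-$. For large $m$,
\begin{equation}\label{sizes}
e^{\ell/4}\le a_\pm\le e^{\ell/2},\qquad
P_+,P_-'\ge\frac1d,\qquad P_0,P_-,P_0',P_+'\le e^{-m\ell/2}.
\end{equation}
In particular the three labels are distinct, so this case does not
arise when $d=2$. The numbers $\tau_+:=P_+-P_+'$ and
$\tau_-:=P_-'-P_-$ are at least $1/(2d)$. Put
$$
b:=e_0+\frac{a_+^{1/4}}{m\sqrt{\tau_+}}\,e_+
-\frac{a_-^{-1/4}}{m\sqrt{\tau_-}}\,e_-,\qquad
n:=e_0-\frac{a_+^{-1/4}}{m\sqrt{\tau_+}}\,e_+
+\frac{a_-^{1/4}}{m\sqrt{\tau_-}}\,e_-.
$$
Then $Tn\ne0$, and $b\cdot Tn=\tau_+b_+n_+-\tau_-b_-n_-=0$. In what
follows, the constants in error terms involving $m$ depend only on $d$
and $\ell$. We have $b\cdot n=1+O(m^{-2})$ and
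$$
\sigma:=\sum_iP_ib_in_i=\sum_iP_i'b_in_i=-m^{-2}+O(m^{-3}).
$$

Consider
$$
G(t):=(I+tbn^T)\,G\,(I+tnb^T)=G+tE+t^2(n\cdot Gn)\,bb^T,
$$
where $E_{ij}=b_in_j\lambda_j+\lambda_in_ib_j$. Expanding the $m$th
power and then the logarithm, we find that
\begin{equation}\label{first}
\frac1m\log\tr G(t)^m=\frac\ell2+2\sigma t+At^2+\cdots,
\end{equation}
with
\begin{align*}
A&=(n\cdot Gn)\sum_i\frac{P_ib_i^2}{\lambda_i}
+\frac12\sum_{i,j}c_{ij}E_{ij}^2-2m\sigma^2,\\
c_{ij}&=\frac1{\tr G^m}\sum_{k=0}^{m-2}\lambda_i^k\lambda_j^{m-2-k}.
\end{align*}
Only the indices $0,+,-$ contribute. We have
$c_{ij}=O(m\max\{P_i,P_j\})$, so by \eqref{sizes} the terms with no
index $+$ are exponentially small in $m$. The terms involving $E_{++}$
and $E_{+-}$ are $O(m^{-3})$, because these entries are $O(m^{-2})$.
Finally, $n\cdot Gn=1+O(m^{-2})$, $E_{+0}=b_++a_+n_+$, and
$c_{+0}\le P_+/(a_+(a_+-1))$. Hence
\begin{align*}
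A&\le\frac{P_+b_+^2}{a_+}+\frac{P_+(b_++a_+n_+)^2}{a_+(a_+-1)}+O(m^{-3})\\
&=P_+\,\frac{b_+^2+2b_+n_++a_+n_+^2}{a_+-1}+O(m^{-3})
=\frac{2}{m^2(1+\sqrt{a_+})}+O(m^{-3}).
\end{align*}

Next, $G(t)^{-1}=(I+snb^T)\,G^{-1}(I+sbn^T)$, where
$$
s=-\frac{t}{1+t\,b\cdot n}=-t+(b\cdot n)t^2+\cdots.
$$
The same calculation applies with $(G,b,n,t,+)$ replaced by
$(G^{-1},n,b,s,-)$, and gives
\begin{equation}\label{second}
\frac1m\log\tr G(t)^{-m}=\frac\ell2+2\sigma s+A's^2+\cdots,
\end{equation}
where $A'\le2m^{-2}/(1+\sqrt{a_-})+O(m^{-3})$. Add \eqref{first} and
\eqref{second}, and read off the coefficient of $t^2$:
$$
S_G(bn^T,bn^T)=A+A'+2\sigma\,(b\cdot n)
\le\frac1{m^2}\Bigl(\frac4{1+e^{\ell/8}}-2\Bigr)+O(m^{-3}).
$$
This is negative for large $m$.
\end{proof}

Given $\ell$, we fix such an $m$, and let $\cK$ be the compact set of
positive-definite symmetric $G$ with $\det G=1$ and $\Phi(G)\le2\ell$.
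The next lemma is the step that removes distortion.

\begin{lemma}\label{descent}
Let $\ell>0$ and $\kappa,\beta\in(0,1)$. There exist $\gamma,\eps>0$
with the following property. Let $X$ be $\kappa$-porous and let
$G:\R^d\to\cK$ be $\eps$-Lipschitz. Then there is a smooth vector field
$u$, supported in $U(X,2)$ and with $\|u\|\le\beta$, such that
$$
\Phi\bigl((I+Du(y))\star G(y)\bigr)\le\ell-\gamma
$$
for every $y\in U(X,\kappa/2)$ with $\Phi(G(y))\le\ell$.
\end{lemma}

\begin{proof}
We first construct a field $u^G$ for each \emph{constant} $G\in\cK$,
with no restriction on its support. Write $T=T(G)$, and let
$\Lambda:=\{G\in\cK:\Phi(G)=\ell\}$.

Suppose that $G_0\in\Lambda$ and $T(G_0)$ is singular, and take $b,n$
from Lemma~\ref{concave}. For $G$ near $G_0$, let $b(G)$ be the
orthogonal projection of $b$ onto $(Tn)^\perp$. Then $b(G)$ is
continuous, and $b(G),n$ satisfy \eqref{three} on a neighbourhood of
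$G_0$. By compactness, $\Lambda$ is covered by
$V_0:=\{G\in\cK:\det T\ne0\}$ together with finitely many such
neighbourhoods $V_1,\dots,V_J$, with vectors $b_i(G),n_i$. Choose
continuous functions $\theta_i:\cK\to[0,1]$, compactly supported in
$V_i$, such that $\sum_{i=0}^J\theta_i>0$ on $\Lambda$. Multiplying
$n_2,n_3,\dots$ in turn by large constants preserves \eqref{three}, and
lets us assume that
\begin{equation}\label{lac}
|Tn_j|>|Tn_i|\quad\text{on }\supp\theta_j,\qquad1\le i<j\le J.
\end{equation}

Let $B_i:=\theta_i(G)b_i(G)n_i^T$, taken to be $0$ off $V_i$, and let
$$
u_1^G(y):=\sum_{i=1}^J\theta_i(G)\,b_i(G)\sin(n_i\cdot y).
$$
Then $Du_1^G=\sum_iB_i\cos(n_i\cdot y)$, so $\tr(T\,Du_1^G)=0$. Also,
$$
S_G(Du_1^G,Du_1^G)=\frac12\sum_{i=1}^JS_G(B_i,B_i)
+\sum_\nu a_\nu(G)\cos(\xi_\nu\cdot y).
$$
In the last sum, which is finite, each frequency $\xi_\nu$ is either
$n_i+n_j$, or $n_i-n_j$ with $i\ne j$, and its coefficient is
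$a_\nu=\frac12S_G(B_i,B_j)$. By \eqref{three} and \eqref{lac},
$T\xi_\nu\ne0$ on $\supp a_\nu$. With $w$ as in Lemma~\ref{sink}, we
may therefore define
$$
u_2^G(y):=\theta_0(G)\,T^{-1}w(y)
-\sum_\nu\frac{a_\nu(G)\,T\xi_\nu}{2|T\xi_\nu|^2}\sin(\xi_\nu\cdot y).
$$
The coefficients, extended by $0$, are continuous on $\cK$. On
$U(X,\kappa/2)$ we have
$$
2\tr(T\,Du_2^G)=-2\theta_0(G)-\sum_\nu a_\nu(G)\cos(\xi_\nu\cdot y).
$$

For $0<t\le1$, put $u^G:=tu_1^G+t^2u_2^G$. Then $\|u^G\|=O(t)$. For
small $t$, \eqref{taylor} shows that, on $U(X,\kappa/2)$,
$$
\Phi((I+Du^G)\star G)=\Phi(G)-t^2\zeta(G)+O(t^3),
$$
where $\zeta:=2\theta_0-\frac12\sum_iS_G(B_i,B_i)$. The implied
constants depend only on $d,\ell,m,\kappa$. The function $\zeta$ is
continuous and non-negative, and it is positive on $\Lambda$. Hence
$\ell-\Phi+\zeta\ge c$ on the compact set $\{\Phi\le\ell\}$, for some
$c>0$, and on this set
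$$
\Phi-t^2\zeta\le\ell-t^2(\ell-\Phi+\zeta)\le\ell-ct^2.
$$
For all sufficiently small $t$, it follows that
\begin{equation}\label{const}
\Phi((I+Du^G)\star G)\le\ell-\tfrac12ct^2
\quad\text{on }U(X,\kappa/2),\text{ if }\Phi(G)\le\ell.
\end{equation}

Now let $G$ be an $\eps$-Lipschitz field. Take a fixed
lattice-periodic smooth partition of unity $(\phi_j)$, with $\phi_j$
supported in $B(z_j,1)$. Take a smooth function $\chi$ that equals $1$
on $U(X,1)$, is supported in $U(X,2)$, and has $\|\chi\|\le C(d)$. Set
$$
u:=\chi\sum_j\phi_j\,u^{G(z_j)}.
$$
Then $\|u\|=O(t)$. We fix $t$ so small that $\|u\|\le\beta$ and
\eqref{const} holds, and we let $\gamma:=ct^2/4$.

Let $y\in U(X,\kappa/2)$ and $G_*:=G(y)$. Near $y$ we have
$$
u-u^{G_*}=\sum_j\phi_j\,\bigl(u^{G(z_j)}-u^{G_*}\bigr),
$$
and $|G(z_j)-G_*|\le\eps$ for the terms that contribute at $y$. The map
$G\mapsto u^G$ is uniformly continuous on $\cK$ with respect to
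$\|\cdot\|$, with a modulus that does not depend on $X$. Thus
$|Du(y)-Du^{G_*}(y)|\to0$ uniformly as $\eps\to0$. For small $\eps$,
the lemma follows from \eqref{const}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{avoid}]
We choose the constants in the following order. Define $\ell$ by
$e^{(d-1)\ell}=1+\eta$, take $m$ and $\cK$ as above, and take $\kappa'$
from Lemma~\ref{inv}. Let $C_1\ge1$ be a Lipschitz constant, in each
variable, for both of the maps
$$
(E,G)\mapsto(I+E)\star G,\qquad(E,G)\mapsto\Phi((I+E)\star G)
$$
on $\{|E|\le\frac12\}\times\cK$. Let
$\beta:=\min\{\eta/8,\ell/(2C_1)\}$, and obtain $\gamma,\eps$ from
Lemma~\ref{descent} applied with $\kappa'$ and $\beta$. Fix a smooth
function $\chi_0$ that equals $1$ on $B(0,\frac14)$ and is supported in
$B(0,\frac12)$. Choose $\delta\in(0,\frac18]$ with
$\delta\|\chi_0\|\le\min\{\beta,\gamma/C_1\}$, and set
$\rho:=\kappa'\delta/2$. Finally, let $M\ge2$ be large.

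We construct diffeomorphisms $f_k$, starting with $f_0=\mathrm{id}$,
such that $X_k:=f_k(X)$ and $G_k:=G_{f_k}$ have these properties.
\begin{enumerate}
\item[(i)] $\Phi(G_k)\le2\ell$ everywhere, and $\Phi(G_k)\le\ell$ on
$U(X_k,2r_k)$.
\item[(ii)] $G_k$ is $(\eps/r_k)$-Lipschitz.
\item[(iii)] If $k\ge1$, then $|f_k-f_{k-1}|\le2\beta r_{k-1}$ and
$\dist(X_k,Z_{k-1})\ge2\rho r_{k-1}$.
\end{enumerate}
They hold for $k=0$. Suppose that $f_0,\dots,f_k$ have been
constructed. By \eqref{qc}, and since $\sum_j2\beta r_j\le\eta$, the
map $f_k$ is an $\eta$-perturbation. Hence $X_k$ is $\kappa'$-porous.
For the rest of this step we measure lengths in units of $r_k$. This
preserves $\kappa'$-porosity and does not alter the values of the
strain. Let $W:=U(X_k,2)$.

\emph{Reducing the strain.} Apply Lemma~\ref{descent} to $X_k$ and
$G_k$, and let $g_1:=\mathrm{id}+u$. Since $|Du|\le\frac18$, this is a
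diffeomorphism. It is the identity off $W$, and so maps $W$ onto
itself. Let $G':=G_{g_1\circ f_k}$ and $X':=g_1(X_k)$. By
\eqref{chain} and (i), we have $G'=G_k$ off $W$, while
\begin{gather*}
\Phi(G')\le\ell+C_1\beta\le\tfrac32\ell\quad\text{on }W,\\
\Phi(G')\le\ell-\gamma\quad\text{on }g_1\bigl(U(X_k,\kappa'/2)\bigr).
\end{gather*}
In the original units, $g_1\circ f_k$ is again an $\eta$-perturbation.
Therefore $X'$ is $\kappa'$-porous.

\emph{Avoiding $Z_k$.} Let $Z':=\{z\in Z_k:\dist(z,X')\le\delta\}$. For
each $z\in Z'$, choose $z'$ with $|z'-z|\le\delta$ and
$\dist(z',X')\ge\kappa'\delta$. Put
$$
v(y):=\sum_{z\in Z'}(z-z')\,\chi_0(y-z),\qquad
g_2:=\mathrm{id}+v,\qquad f_{k+1}:=g_2\circ g_1\circ f_k.
$$
The balls $B(z,\frac12)$, $z\in Z_k$, are disjoint, and those with
$z\in Z'$ lie in $W$. Thus $g_2$ is a diffeomorphism equal to the
identity off $W$, and $\|v\|\le\min\{\beta,\gamma/C_1\}$. For
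$z\in Z'$, it translates $B(z',\kappa'\delta)$ onto
$B(z,\kappa'\delta)$. For $z\in Z_k\setminus Z'$, it fixes
$B(z,\delta)$ pointwise. In either case $B(z,\kappa'\delta)$ is
disjoint from $X_{k+1}=g_2(X')$, and (iii) follows.

The strain is unchanged off $W$, and on $W$ we have
$\Phi(G_{k+1})\le\frac32\ell+C_1\beta\le2\ell$. Moreover,
$\Phi(G_{k+1})\le\ell$ on $g_2g_1(U(X_k,\kappa'/2))$. This set contains
$U(X_{k+1},\kappa'/4)$, because $(g_2g_1)^{-1}$ is $2$-Lipschitz. Hence
(i) holds for $k+1$ if $M\ge8/\kappa'$.

By \eqref{chain}, $G'$ has Lipschitz constant at most
$2C_1(\beta+\eps)$, and $G_{k+1}$ has Lipschitz constant at most
$2C_1(\beta+2C_1(\beta+\eps))$. For large $M$ the latter is at most
$\eps M$, which is (ii) for $k+1$. The induction is complete.

Return to the original units. By (iii), $f_k$ converges uniformly to a
map $f$ with $|f(x)-x|\le\eta$. By (Q2), $f$ is an $\eta$-perturbation.
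If $M\ge1/\rho$, then $|f-f_{k+1}|\le4\beta r_{k+1}\le\rho r_k$, and so
$\dist(f(X),Z_k)\ge\rho r_k$.
\end{proof}

\subsection{Random defects}
Let $M$ be an integer, let $r_k=M^{-k}$, and let $\cD_k$ be the set of
cubes $r_k(z+[0,1]^d)$ with $z\in\Z^d$. The members of $\cD_0$ are
called {\dof unit cubes}. We write $aQ$ for the cube concentric with
$Q$ and $a$ times as large. The recursion in the next proof is a
variant of that in \cite{ccd}.

\begin{lemma}\label{defects}
Let $\kappa,\eta\in(0,1)$ and $R\ge1$, and let $M$ be sufficiently
large. Suppose that the cubes of $\bigcup_{k\ge0}\cD_k$ are
{\dof defective} independently, each with probability at most $q$,
where $q\le\frac14(3M)^{-2d}$. One may declare certain unit cubes
{\dof bad} in such a way that the following hold.
\begin{enumerate}
\item[(a)] A unit cube $Q$ is bad with probability at most $2q$, and
this event is determined by the states of the cubes contained in $4Q$.
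\item[(b)] For every $\kappa$-porous $X$ there is an
$\eta$-perturbation $f$ such that $\dist(f(X),Q)\ge Rr_k$ for every
$k\ge0$ and every defective $Q\in\cD_k$ that is not contained in a bad
unit cube.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two cubes of $\cD_k$ \emph{distant} if their centres are at
$\ell^\infty$-distance at least $4r_k$. A cube is $0$-bad if it is
defective. A cube $Q\in\cD_k$ is $(j+1)$-bad if it is defective, or if
$3Q$ contains two distant $j$-bad cubes of $\cD_{k+1}$. These events
increase with $j$, and we call a cube bad if it is $j$-bad for some
$j$.

Take $M\ge3$. By induction, the event that $Q$ is $j$-bad is determined
by the cubes contained in $4Q$. In particular, it is independent of the
corresponding event for a distant cube. If $q_j$ is the supremum over
$Q$ of its probability, then $q_0\le q$ and
$$
q_{j+1}\le q+(3M)^{2d}q_j^2.
$$
Hence $q_j\le2q$ for all $j$, which proves (a).

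Let $Y_k$ be the set of centres of those bad cubes of $\cD_{k+1}$ whose
parents in $\cD_k$ are not bad. Suppose that two points of $Y_k$ are at
distance less than $r_k$. Both of their cubes lie in $3Q$, where $Q$ is
the parent of the first. Since $Q$ is not bad, the two cubes are not
distant. Therefore, if $Z_k$ is a maximal $r_k$-separated subset of
$Y_k$, every point of $Y_k$ is within $4\sqrt d\,r_{k+1}$ of $Z_k$.

Let $f$ be given by Proposition~\ref{avoid} for these sets $Z_k$. Let
$Q\in\cD_k$ be as in (b), and let $Q'$ be the largest bad cube
containing $Q$. Then $Q'\in\cD_{j+1}$ for some $j$ with $0\le j<k$, and
its centre lies in $Y_j$. Thus
$$
\dist(f(X),Q)\ge\rho r_j-5\sqrt d\,r_{j+1}\ge Rr_k,
$$
provided that $M\ge(R+5\sqrt d)/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{defects} with $R=1$ and with $M$ a large power of $N$.
Declare $Q\in\cD_k$ defective if it contains a deleted cube whose side
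lies in $[r_{k+1},r_k)$. Cubes outside $[0,1]^d$ are never defective.
These events are independent, and have probability at most
$q:=2M^d(1-p)$. We may assume that $q\le\frac14(3M)^{-2d}$, since
otherwise the claim is trivial for large $C$.

With probability at least $1-2q$, the cube $[0,1]^d$ is not bad. On
this event the set $f(X)$ meets no defective cube, and hence no deleted
cube. A point of $[0,1]^d$ that lies in no deleted cube belongs to $F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spheres}]
(a) After a similarity we may assume that
$X\subseteq[\frac14,\frac34]^d$. Let $\eta<\min\{\frac14,K-1\}$, and
take $p>N^{-d}$ so large that the event of Theorem~\ref{main} has
probability at least $\frac12$. On that event $f(X)\subseteq F$. Given
$F_j$, the corresponding rescaled events in the cubes that make up
$F_j$ are independent, and any one of them suffices. The number of
these cubes is a supercritical branching process, so it tends to
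infinity almost surely on $\{F\ne\varnothing\}$.

(b) A {\dof plaquette} is a $(d-1)$-dimensional face of a cube
$z+[-\frac12,\frac12]^d$ with $z\in\Z^d$. We use the following theorem
of Grimmett and Holroyd \cite[Thm~1]{gh}. If plaquettes are occupied
independently with probability less than $(2d-1)^{-2}$, then almost
surely some finite union of unoccupied plaquettes is a topological
$(d-1)$-sphere enclosing the origin, and this sphere may be chosen so
that its radius has an exponentially decaying tail.

Every union of plaquettes is $\kappa$-porous with
$\kappa=1/(2\sqrt d)$. Apply Lemma~\ref{defects} with this $\kappa$,
with $\eta=\frac14$ and $R=1$, and with defects defined as above but
now in every unit cube. Call a plaquette occupied if it is within
distance $1$ of a bad unit cube. These events have a finite range of
dependence, and their probabilities tend to $0$ as $p\to1$. By
\cite{lss}, they are stochastically dominated by independent events
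whose density also tends to $0$.

For large $p$ we thus obtain a sphere $X$ of unoccupied plaquettes,
with the required tail bound. Its image $f(X)$ meets no bad unit cube,
and so lies in $F^\infty$. The point $f^{-1}(0)$ lies in
$(-\frac12,\frac12)^d$, and hence is enclosed by $X$. Therefore $f(X)$
encloses the origin.
\end{proof}

In the remaining proofs, a point on a common face of two cubes is
assigned to one of them by the usual half-open convention. Let
$Q_0:=[0,1]^d$, with centre $o$.

\begin{proof}[Proof of Theorem~\ref{soup}]
Apply Lemma~\ref{defects} to $X=\partial B(o,\frac14)$, with $R=2$ and
$\eta<\min\{\frac18,K-1\}$. Declare $Q\in\cD_k$ defective if it
contains the lexicographically least point of some member of the soup
with diameter in $(r_{k+1},r_k]$. These events are independent. By
invariance and \eqref{thin}, their probabilities are at most
$C(M,\mu)\alpha$.

Let $E$ be the event that none of the $3^d$ unit cubes meeting $Q_0$ is
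bad, and that no member of diameter greater than $1$ meets $Q_0$. For
small $\alpha$ it has positive probability. Suppose that $E$ occurs.
The $K$-quasisphere $f(X)$ lies in the interior of $Q_0$ and encloses
$B(o,\frac18)$. If it met a member with diameter in $(r_{k+1},r_k]$, it
would be within $r_k$ of a defective cube of $\cD_k$. That cube would
lie in one of the $3^d$ unit cubes, contrary to
Lemma~\ref{defects}(b). Thus $f(X)$ avoids the soup.

The parts of the soup with diameters in $(2^j,2^{j+1}]$, $j\in\Z$, are
independent, and are identically distributed after rescaling about
$o$. Dilation by $2$ about $o$ therefore acts ergodically. Almost
surely, $E$ occurs at arbitrarily large scales, and the theorem
follows.
\end{proof}

\subsection{Hyperbolic space}
Quasiconformal maps of $\R^d$ have bi-Lipschitz extensions to
$\HH^{d+1}$, by a theorem of Tukia and V\"ais\"al\"a \cite{tv}. For
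small dilatation, the classical method of averaging is enough, and
gives a constant near $1$.

\begin{lemma}\label{extend}
For $L>1$ there exists $\eta>0$ with the following property. To each
$(1+\eta)$-quasiconformal homeomorphism $f$ of $\R^d$ there corresponds
an $L$-bi-Lipschitz diffeomorphism $\hat f$ of $\HH^{d+1}$ such that,
if $\hat f(x,t)=(y,h)$, then
\begin{equation}\label{shadow}
f(\overline{B(x,t)})\subseteq B(y,2h),\qquad h\le\diam f(B(x,t)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth radial probability density supported in
$B(0,1)$, and put
$$
f_t(x):=\int f(x+tz)\varphi(z)\,dz,\qquad
\hat f(x,t):=\bigl(f_t(x),\,t|\det Df_t(x)|^{1/d}\bigr).
$$
If $A$ and $A'$ are similarities, then $\hat A$ and $\hat A'$ are their
isometric extensions, and $\widehat{AfA'}=\hat A\hat f\hat A'$. To
check \eqref{shadow}, and to estimate $D\hat f$, we may therefore take
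$(x,t)=(0,1)$ and replace $f$ by any $A\circ f$.

By (Q2), if $\eta$ is small then some $A\circ f$ is uniformly as close
as we wish to the identity on $B(0,2)$. The derivatives of $f_t(x)$ at
$(0,1)$ are integrals of $f$ against fixed kernels. Hence $\hat f(0,1)$
and $D\hat f(0,1)$ are close to $(0,1)$ and $I$, respectively. This
gives \eqref{shadow}, and shows that $D\hat f$ changes hyperbolic
lengths by a factor between $1/L$ and $L$ at every point. Since
$\HH^{d+1}$ is complete, such a map is a covering. Since $\HH^{d+1}$ is
simply connected, it is an $L$-bi-Lipschitz diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
(a) Let $\eta\le e^{-D}/100$ be as in Lemma~\ref{extend}. After a
similarity we may assume that $X\subset B(o,\eta)$. Apply
Lemma~\ref{defects} with $R=4e^{2D}$, declaring $Q\in\cD_k$ defective
if the box $Q\times(r_{k+1},r_k]$ contains a point of $\Pi$. The boxes
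are disjoint and mutually isometric, so the hypothesis of the lemma
holds at low intensity. By part (a) of the lemma, almost surely some
unit cube is not bad. Translating, we may suppose that it is $Q_0$. Let
$f$ be the resulting perturbation.

Let $(x,t)\in\hull X$. By considering half-spaces bounded by
hemispheres centred at $x$ and at $o$, we see that
$\dist(x,X)\le t\le\eta$. By \eqref{shadow}, the point
$(y,h):=\hat f(x,t)$ satisfies $\dist(y,f(X))\le2h$ and $h\le4\eta$.

Suppose that some $(y',h')\in\Pi$ is within hyperbolic distance $D$ of
$(y,h)$. Then $e^{-D}h\le h'\le e^Dh$ and $|y'-y|\le e^Dh$, so that
$$
\dist(y',f(X))\le3e^Dh\le3e^{2D}h'.
$$
By the choice of $\eta$, we have $h'<1$, and $y'$ lies in the interior
of $Q_0$. Thus $(y',h')$ lies in the box over some $Q\in\cD_k$ with
$Q\subseteq Q_0$. This cube is defective and satisfies
$\dist(f(X),Q)\le3e^{2D}r_k$, contrary to Lemma~\ref{defects}(b).

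(b) Let $\iota:\Gamma\to\HH^{d+1}$ be a quasi-isometry, and let $\Pi$
be the image of the set of closed vertices. Each box contains the
images of boundedly many vertices. The proof of (a) therefore applies
at high density, for any given $D$. It yields a $2$-bi-Lipschitz
embedding $g:\HH^d\to\HH^{d+1}$ whose image stays at distance greater
than $D$ from $\Pi$.

For $x\in\HH^d$, choose a vertex $v(x)$ with $\iota(v(x))$ at bounded
distance from $g(x)$. Then $v$ is a quasi-isometric embedding in
$\Gamma$. If $\dist(x,x')\le1$, then $v(x)$ and $v(x')$ are joined by a
path of bounded length, whose image under $\iota$ stays within a
bounded distance of $g(x)$. These bounds do not depend on $D$, so all
such paths are open if $D$ is large enough. Hence $v$ is also a
quasi-isometric embedding in an open cluster.
\end{proof}

\section{Critical values}\label{sec:crit}

For a non-empty compact set $X\subset\R^d$, let $p_{\rm c}(X)$ be the
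infimum of those $p$ for which, with positive probability, $F$ contains
the image of $X$ under a quasiconformal homeomorphism of $\R^d$. The
{\dof conformal dimension} $\Cdim X$ is the infimum of the Hausdorff
dimensions of the quasisymmetric images of $X$.

\begin{prop}\label{crit}
If $X$ is non-empty, compact and porous, then
$$
N^{\Cdim X-d}\le p_{\rm c}(X)<1.
$$
The supremum of $p_{\rm c}(X)$ over such sets is $1$. Moreover, for
each $s<d$ and all $p$ sufficiently close to $1$, we have $\Cdim F\ge s$
almost surely on $\{F\ne\varnothing\}$.
\end{prop}

\begin{proof}
The upper bound is part of Corollary~\ref{spheres}(a). Almost surely on
$\{F\ne\varnothing\}$, the Hausdorff dimension of $F$ is
$d+\log p/\log N$; see \cite{kt}. Quasiconformal homeomorphisms of
$\R^d$ are quasisymmetric, and the lower bound follows.

Let $A\subset[0,1]$ be a middle-interval Cantor set of dimension $a<1$.
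The set $X=A\times[0,1]^{d-1}$ is porous, and $\Cdim X=d-1+a$ by
\cite[Prop.~4.1.11]{mt}. Letting $a\to1$, we obtain the second claim
from the lower bound, and the third from Corollary~\ref{spheres}(a).
\end{proof}

For comparison, Rossi and Suomala \cite{rs} proved that $\Cdim F$ is
strictly smaller than the Hausdorff dimension of $F$ when $p<1$.
Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{aep} proved that the
conformal dimension equals $d$ in the variant whose retention
probabilities tend to $1$ with the level.

Our method applies only for $p$ close to $1$. Let $p_{\rm s}$ be the
critical probability for sheet percolation. Let $p_{\rm top}$ and
$p_{\rm qc}$ be those for $F$ to contain a topological $(d-1)$-sphere
and a quasisphere, respectively. We have shown that
$p_{\rm top}\le p_{\rm qc}<1$.

\begin{question}
For $d\ge3$, is there an interval of $p$ in which $F$ contains sheets
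but no topological $(d-1)$-sphere? That is, do we have
$p_{\rm s}<p_{\rm top}$?
\end{question}

\begin{question}
Do $p_{\rm top}$ and $p_{\rm qc}$ coincide?
\end{question}

\end{document}
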